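# Mirror positivity forces Gaussian limits: universality of gradient fields and the failure of edge-preserving difference priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$. We prove that a mixing gradient field on $\mathbb Z^d$ with square-integrable increments converges to a multiple of the Gaussian free field if it is reflection positive in the coordinate and diagonal mirrors. This gives the scaling limit of the zero-slope $\nabla\phi$ model for every even convex potential, and for every bounded integrable Gaussian scale mixture, however heavy its tails. Consequently no rescaling of the total variation, $\ell_p$, Cauchy or Student difference prior preserves edges in the continuum. More generally, no sequence of mirror-positive priors converges locally in $L^1$ to a nonconstant function.

## 1. Introduction

A *difference prior* gives a discrete image $\phi$ the formal density $\prod_{x\sim y}e^{-V(\phi_x-\phi_y)}$. Lassas and Siltanen [LS] showed that in one dimension the total variation prior, $V(t)=|t|$, becomes Gaussian under mesh refinement. Hosseini [Ho] developed heavy-tailed priors and proposed jump processes as a replacement, and [MRHL] proposed Cauchy differences. In one dimension, suitable difference priors do converge to jump processes. The question for imaging is whether this can happen when $d\ge2$.

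In statistical mechanics the same measure is the $\nabla\phi$ model. Its scaling limit is conjectured to be a Gaussian free field (GFF) for essentially every $V$; see [AW, BCS]. Brascamp, Lieb and Lebowitz [BLL] conjectured in 1975 that its fluctuations are bounded when $d\ge3$.

### 1.1 Results

Throughout, $d\ge2$. A *gradient field* is a random function $\phi:\mathbb Z^d\to\mathbb R$ modulo constants. Let $\mathcal F_A$ be generated by the differences $\phi_x-\phi_y$ with $x,y\in A$, and let $\tau_x$ translate observables by $x$. The *roots* are $\pm e_i$ and $\pm e_i\pm e_j$ for $i\ne j$. Write $\theta_v$ for reflection in $v^\perp$.

Call $\phi$ **mirror-positive** if its law is invariant under all $\tau_x$ and $\theta_v$, and
$$\mathbb E[\theta_v\bar F\cdot F]\ge0\qquad\text{for every root }v\text{ and every }F\in L^2(\mathcal F_{\{x\cdot v\ge0\}}).$$
For a difference prior with even $V$ on a symmetric region, this inequality holds because the two sides are independent mirror images given the heights on the mirror. Call $\phi$ **mixing** if $\operatorname{Cov}(F,\tau_xG)\to0$ as $|x|\to\infty$ for all $F,G\in L^2$.

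For real $g\in C_c^\infty(\mathbb R^d)$ with $\int g=0$, put
$$\Phi_N(g)=N^{(d-2)/2}\int g(x)\,\phi_{\lfloor Nx\rfloor}\,dx,\qquad \|g\|_{-1}^2=\langle g,(-\Delta)^{-1}g\rangle .$$

**Theorem 1.** *Let $\phi$ be mirror-positive and mixing, with $\mathbb E(\phi_{e_1}-\phi_0)^2<\infty$. There is $\sigma\in[0,\infty)$ such that, for every such $g$,*
$$\Phi_N(g)\Longrightarrow\mathcal N(0,\sigma^2\|g\|_{-1}^2),$$
*and the variances converge. If $d=2$, then $\mathbb E(\phi_x-\phi_0)^2=(\sigma^2/\pi+o(1))\log|x|$. If $d\ge3$, then $\phi$ has a stationary square-integrable representative.*

**Theorem 2.** *Theorem 1 applies in each of the following cases. In (A) and (C), $\sigma>0$.*

* **(A)** *$V:\mathbb R\to[0,\infty]$ is even, convex, finite near $0$, and tends to infinity. The law of $\phi$ is Sheffield's zero-slope Gibbs state $\mu_V$.*
* **(B)** *$d=2$, the heights are integers, and $V$ is even, convex, finite at $1$, and tends to infinity. Again the law is $\mu_V$.*
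* **(C)** *$w=e^{-V}$ is integrable and $w(t)=\int e^{-\kappa t^2/2}\gamma(d\kappa)$ for a probability measure $\gamma$ on $(0,\infty)$. The law is the infinite-volume limit with zero boundary values. The isotropic density $\prod_x w\big((\sum_{y\sim x}(\phi_y-\phi_x)^2)^{1/2}\big)$ is also allowed if $\int|t|^{2d+1}w<\infty$.*

Case (A) includes Huber potentials and uniformly random real Lipschitz functions (the hammock potential). It proves the infinite-volume form of the Brascamp–Lieb–Lebowitz conjecture for all even convex potentials. Case (B) gives a nondegenerate GFF limit exactly when the surface is logarithmically rough. It includes the integer solid-on-solid model, whose scaling limit is listed as open in [AW]. Case (C) includes $|t|^p$ for $0<p\le2$, all Student and symmetric stable weights, and the symmetric isotropic total variation.

For the Bayesian consequence, take $\phi$ from (A) or (C) and put $u_N=\varepsilon_N\phi_{\lfloor N\cdot\rfloor}$ with $\varepsilon_N>0$. Fix the additive constant by $\int u_Ng_0=0$, where $g_0$ is a test function of integral one. Let $r_N=\varepsilon_NN^{1-d/2}$. For total variation with regularization parameter $\alpha_N$, this gives $r_N=N^{d/2}/\alpha_N$.

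**Corollary 3.** *If $r_N\to0$, then $\langle u_N,g\rangle\to0$ in probability for every test function $g$. If $r_N\to\infty$, then $|\langle u_N,g\rangle|\to\infty$ in probability for every nonzero $g$ of mean zero.*

*If $r_N\to r\in(0,\infty)$, the prior converges to $r\sigma$ times the GFF. Suppose one observes $y=Au+\mathcal N(0,\Sigma)$, where $\Sigma>0$ and $Au=(\langle u,g_j\rangle)_{j\le m}$ for test functions $g_j$. Then the posterior and its mean converge when tested against test functions. The limiting mean is the minimizer of*
$$|\Sigma^{-1/2}(y-Au)|^2+(r\sigma)^{-2}\int|\nabla u|^2,\qquad \int ug_0=0 .$$

So the conditional mean becomes quadratic Tikhonov regularization. Letting the shape of the potential depend on the mesh does not produce an edge-preserving prior either.

**Theorem 4.** *Let $\phi^{(N)}$ be any mirror-positive fields, with no moment or mixing assumption. Suppose $\phi^{(N)}_{\lfloor N\cdot\rfloor}$, with some choice of additive constants, converges in law in $L^1_{\rm loc}(\mathbb R^d)$. Then the limit is almost surely a constant function.*

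In particular, no nontrivial prior on $BV_{\rm loc}(\mathbb R^d)$, such as the stationary jump field of [Ho, §3.2], is such a limit.

### 1.2 Previous work

The GFF limit was known for the following real-valued models, apart from perturbative regimes surveyed in [BCS]:

* $0<c\le V''\le C$ [NS, GOS], with extensions to unbounded $V''$ [AT];
* Gaussian mixtures with $\gamma$ compactly supported in $(0,\infty)$ [BS], and certain subquadratic mixtures [Ye];
* $V(t)=\sqrt{\delta+t^2}$ with $\delta\ge0$ [AW], which includes anisotropic total variation;
* even $V$ with bounded $V''$ and $V'(t)\ge\alpha t$ for $t\ge0$ [BCS].

Several particular planar models were treated in 2026. These are the six-vertex model [DKLM, OAI], and the discrete Gaussian model and Lipschitz heights on the triangular lattice [OAI]. Upper bounds on fluctuations were known for large classes [MP, Da, Se], which exclude the hammock potential. Qiu [Q] combined coordinate and diagonal mirrors to prove rotational invariance of subsequential limits of spin *two-point functions*.

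To my knowledge Theorems 1 and 4 are new, and so is Theorem 2 outside the listed cases. Our results concern infinite volume and zero slope. Some of the cited works also treat boundaries or tilts, and [BCS] covers nonconvex potentials outside (C).

The proof has two parts. First, concavity along all root directions forces the spectral density to be asymptotic to $\sigma^2/|k|^2$. Second, a one-dimensional central limit theorem is applied in each coordinate in turn. That theorem is in the spirit of Kipnis and Varadhan [KV], but needs no Markov property.

The spectral representation and its monotonicity are classical; see [ADC]. The use of FKG for conductances comes from [Bu, Se]. The use of rare bad edges for lower bounds is adapted from [MiP].

## 2. The two-point function

Write $\hat f(k)=\sum_xf(x)e^{ik\cdot x}$ for $k\in\mathbb T^d=[-\pi,\pi]^d$. Lebesgue measure in frequency variables always carries a factor $1/2\pi$ per coordinate. Put $\boldsymbol\pi=(\pi,\dots,\pi)$ and
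$$z(a)=2-2\cos a,\qquad P_\lambda(a)=\frac{1-\lambda^2}{(1-\lambda)^2+\lambda z(a)}\quad(|\lambda|<1).$$
The measure $P_\lambda(da)=P_\lambda(a)\,da$ has Fourier coefficients $\lambda^{|n|}$. For $\lambda=1$ and $\lambda=-1$, interpret it as the unit mass at $0$ and at $\pi$ respectively.

For a root $v$, parametrize the torus bijectively by $k=p+av$. Here $a\in[-\pi,\pi)$, and $p$ ranges over a fundamental domain in $v^\perp$ that contains a neighbourhood of $0$.

Let $\nu$ be a positive measure on $\mathbb T^d\setminus\{0\}$, finite away from $0$ and invariant under every $\theta_v$. Call it **admissible** if, for every root, it can be written in these coordinates as
$$\nu(dp,da)=\int_{\lambda\in[-1,1]}P_\lambda(da)\,\rho(d\lambda,dp),\qquad\rho\ge0. \tag{1}$$

Here is the source of (1). Let $C$ be positive definite on $\mathbb Z^d$, and suppose the kernel $C(x-\theta_vy)$ is positive semidefinite on $\{x\cdot v\ge0\}$. This half-space is a semigroup with involution $x\mapsto-\theta_vx$. Every bounded positive definite function on an abelian semigroup with involution is a positive mixture of bounded characters [BCR, §4.2].

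The bounded characters here are $\lambda^{x\cdot v}e^{ip\cdot x}$ with $\lambda\in[-1,1]$. Indeed, a character has the form $e^{ip\cdot x}$ on the mirror, and compatibility with the involution makes the remaining factor $\lambda$ real. So the spectral measure of $C$ has the form (1).

Now let $\phi$ satisfy the hypotheses of Theorem 1. Its increments are centred by symmetry. By mixing, their spectral measure gives no mass to any set $\{k:e^{ik\cdot y}=c\}$ with $y\in\mathbb Z^d\setminus\{0\}$. The spectral theorem for stationary increments therefore gives a measure $\nu$ with $\int|k|^2d\nu<\infty$ such that
$$\mathbb E|\phi(f)|^2=\int|\hat f|^2d\nu,\qquad \phi(f)=\sum_x f(x)\phi_x, \tag{2}$$
for finitely supported $f$ of sum zero.

For $y\perp v$, the covariance of the translates of $\phi_y-\phi_0$ is a function $C$ as above. So $|e^{ip\cdot y}-1|^2\nu$ has the form (1). Dividing by this function of $p$, which is nonzero $\nu$-almost everywhere if $y\ne0$, shows that $\nu$ is admissible.

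**Proposition 5.** *An admissible measure has a continuous density $S$ on $\mathbb T^d\setminus\{0,\boldsymbol\pi\}$, with the following properties.*

1. *For each root $v$ and almost every $p$, there is a finite measure $\rho_p$ on $(-1,1)$ with $S(p+av)=\int P_\lambda(a)\rho_p(d\lambda)$ for $|a|<\pi$.*
2. *The function $z(t)S(te_1)$ is nondecreasing on $(0,\pi)$. For $0<|k|_\infty\le1$, $S(k)$ is comparable to $S(|k|_\infty e_1)$, with constants depending only on $d$.*
3. *The limit $\sigma^2=\lim_{k\to0}|k|^2S(k)$ exists and is finite.*

*Proof.* **Regularity.** We have $|\partial_aP_\lambda|\le2P_\lambda/|\sin a|$. Hence, as measures on $\{\sin a\ne0\}$,
$$|\partial_v\nu|\le\frac{2\nu}{|\sin a|},\qquad a=\frac{k\cdot v}{|v|^2}. \tag{3}$$

At any $k\notin\{0,\boldsymbol\pi\}$, the roots with $\sin a\ne0$ span $\mathbb R^d$. If some $k_i\notin\{0,\pi\}$, they include $e_i$ and, for each $j\neq i$, one of $e_i\pm e_j$. Otherwise, for each $i$ there is $j$ with $k_j\ne k_i$, and they include both $e_i\pm e_j$.

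Thus $|\nabla\nu|\le C\nu$ locally. Mollifying shows that $\nu$ has a density satisfying $S(k)\le e^{C|k-k'|}S(k')$ locally. By connectedness, $S$ vanishes identically or is everywhere positive. We may assume the latter.

Disintegrating (1) gives assertion 1 for almost every $a$. It extends to $0<|a|<\pi$ by continuity. It extends to $a=0$ by monotone convergence, treating the two signs of $\lambda$ separately.

If $|k_i|=|k|_\infty\le1$, apply (3) to $e_i$ and to $e_i\pm e_j$, with signs chosen so that $|k\cdot v|\ge|k_i|$. This gives $|\nabla\log S|\le C_d/|k|$, and hence the comparison in assertion 2.

**Concavity.** Put $D=1/S$. The function $1/P_\lambda$ is positive and affine in $z$, and Cauchy–Schwarz gives
$$D(p+av)=\inf\Big\{\int\frac{h(\lambda)^2}{P_\lambda(a)}\,\rho_p(d\lambda):\int h\,d\rho_p=1\Big\}.$$
So $D(p+av)$ is a positive concave function of $z(a)\in(0,4)$. By continuity this holds for every $p$ near $0$. In particular $z(a)S(p+av)$ is nondecreasing in $|a|$, which completes assertion 2.

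Define $\sigma_v^2=\lim_{a\downarrow0}|v|^2z(a)S(av)<\infty$. By symmetry $\sigma_v$ takes one value $\sigma_1$ on coordinate roots and one value $\sigma_2$ on diagonal roots. For $|a|<\delta$ we have $z(a)S(p+av)\le z(\delta)S(p+\delta v)$. Letting $k\to0$ and then $\delta\to0$ gives
$$\limsup_{k\to0}\frac{(k\cdot v)^2}{|v|^2}S(k)\le\sigma_v^2 .$$
Each family of roots spans $\mathbb R^d$. So if $\sigma_1$ or $\sigma_2$ vanishes, assertion 3 holds with $\sigma=0$. Assume both are positive.

**Comparison with the axis.** For small $\delta$, the chord of $D(av)$, as a function of $z$, between $a=\delta/2$ and $a=\delta$ has slope close to $|v|^2\sigma_v^{-2}$. The same holds for $D(p+av)$ when $p$ is small enough. By concavity, chords further to the left are at least as steep. Therefore
$$D(k+sv)-D(k)\ge(\sigma_v^{-2}-o(1))\big(|k+sv|^2-|k|^2\big) \tag{4}$$
whenever $k\ne0$, $k\cdot v\ge0$, $s\ge0$ and $k+sv\to0$.

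By symmetry, take $k_1\ge\dots\ge k_d\ge0$. Move from $k_1e_1$ to $k$ along $e_2,\dots,e_d$. Then (4) gives
$$D(k)\ge(\sigma_1^{-2}-o(1))|k|^2.$$
Taking $k$ along $e_1+e_2$ shows that $\sigma_2^{-2}\ge\sigma_1^{-2}$. Next move from $k$ to $|k|_1e_1$ along the roots $e_1-e_j$. This gives
$$D(k)\le D(|k|_1e_1)-(\sigma_1^{-2}-o(1))(|k|_1^2-|k|^2)=(\sigma_1^{-2}+o(1))|k|^2 .$$
This proves assertion 3. ∎

For the measure in (2) there is no atom at $\boldsymbol\pi$. Thus $\nu=S\,dk$, and
$$S(k)\le C|k|^{-2}\quad\text{outside any fixed neighbourhood of }\boldsymbol\pi. \tag{5}$$

## 3. A central limit theorem in one direction

Single out one coordinate and call it time. Let $\tau$ be the unit time shift, $\theta$ the time reflection, and $\mathcal F_I$ the $\sigma$-field of the slab with times in $I$.

Let $\mathcal H$ be the Hilbert space obtained from $L^2(\mathcal F_{[0,\infty)})$ with the form $\langle F,G\rangle=\mathbb E[\theta\bar F\cdot G]$. Write $[F]$ for the class of $F$, so that $\|[F]\|\le\|F\|_2$.

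If $G$ is $\mathcal F_{[0,R]}$-measurable and $|G|\le1$, then $U_GF=G\,\tau^RF$ induces a contraction of $\mathcal H$. To see this, note that its formal adjoint is $U_{G'}$ with $G'=\tau^R\theta\bar G$. So $A=U_{G'}U_G$ is symmetric for the form and contracts $L^2$. Iterating Cauchy–Schwarz gives
$$\langle F,AF\rangle\le\|[F]\|^{2-2^{1-n}}\langle F,A^{2^n}F\rangle^{2^{-n}}\le\|[F]\|^{2-2^{1-n}}\|F\|_2^{2^{1-n}},$$
and we let $n\to\infty$. In particular $T[F]=[\tau F]$ defines a self-adjoint contraction.

**Lemma 6.** *Let $Z_1,\dots,Z_n\in L^2(\mathcal F_{[0,R]})$ be real, and put*
$$\ell_j(G)=\mathbb E\Big[\exp\Big(i\sum_{l<j}\tau^{lR}Z_l\Big)\,\tau^{jR}G\Big].$$
*There are $\psi_j\in\mathcal H$ such that $\ell_j(G)=\langle\psi_j,[G]\rangle$ for $G\in L^2(\mathcal F_{[0,\infty)})$, and*
$$\sum_j\big\|(1-T^{2R})^{1/2}\psi_j\big\|^2\le2+4\sum_j\mathbb EZ_j^2 .$$

*Proof.* Put $Z_j^*=\tau^R\theta Z_j$, $F_1=1$ and $F_{j+1}=e^{-iZ_j^*}\tau^RF_j$. Then $\theta\bar F_j=\exp(i\sum_{l<j}\tau^{(l-j)R}Z_l)$, so $\psi_j=[F_j]$ represents $\ell_j$.

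By the contraction property,
$$h(s)=\|\psi_j\|^2-\big\|[e^{-isZ_j^*}\tau^RF_j]\big\|^2\ge0\qquad(s\in\mathbb R).$$
Since $|F_j|=1$, we have $|h''|\le\mathbb E(\theta Z_j^*-Z_j^*)^2\le4\mathbb EZ_j^2$. Therefore
$$h(0)\le h(0)+h(2)\le2h(1)+4\mathbb EZ_j^2 .$$
Here $h(0)=\langle\psi_j,(1-T^{2R})\psi_j\rangle$ and $h(1)=\|\psi_j\|^2-\|\psi_{j+1}\|^2$. Sum over $j$. ∎

**Proposition 7.** *Let $X_N$ be centred, square-integrable, $\mathcal F_{[0,1]}$-measurable random vectors in $\mathbb R^n$. Assume the following.*

* **(i)** *The process $(\tau^tX_N)_{t\in\mathbb Z}$ converges in finite-dimensional distributions and second moments to a stationary mixing process $(X_t)$. Moreover $\Gamma_R=\operatorname{Cov}(R^{-1/2}\sum_{t=0}^{R-1}X_t)$ tends to a matrix $\Gamma$.*
* **(ii)** *For each component $X_N^\alpha$, the spectral measure $m_N^\alpha$ of $T$ at $[X_N^\alpha]$ satisfies*
$$\lim_{\delta\downarrow0}\limsup_{N\to\infty}\int_{[1-\delta,1]}\frac{m_N^\alpha(d\lambda)}{1-\lambda}=0 .$$

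*Then, for $f\in C_c^\infty(\mathbb R;\mathbb R^n)$,*
$$Y_N=N^{-1/2}\sum_tf(t/N)\cdot\tau^tX_N\Longrightarrow\mathcal N\Big(0,\int f\cdot\Gamma f\Big).$$

*Proof.* Fix an even $R$, and put
$$B=R^{-1/2}\sum_{t=0}^{R-1}\tau^tX_N,\qquad Z_j=(R/N)^{1/2}f(jR/N)\cdot B .$$
Only $O(N)$ indices $j$ occur. By the triangle inequality, $Y_N-\sum_j\tau^{jR}Z_j\to0$ in $L^2$. Also $\sum_j\mathbb EZ_j^2\to v_R=\int f\cdot\Gamma_Rf$. With $\epsilon_j=\|(1-T^{2R})^{1/2}\psi_j\|$, Lemma 6 gives $\limsup_N\sum_j\epsilon_j^2\le C$, uniformly in $R$.

By (i), $|B|^2$ is uniformly integrable in $N$. Hence $\sum_j\mathbb E|e^{iZ_j}-1-iZ_j+Z_j^2/2|\to0$ and $\prod_j\mathbb Ee^{iZ_j}\to e^{-v_R/2}$. Telescoping bounds the difference between $\mathbb E\exp(i\sum_j\tau^{jR}Z_j)$ and this product by $\sum_j|\ell_j(e^{iZ_j}-\mathbb Ee^{iZ_j})|$. Thus
$$\big|\mathbb Ee^{iY_N}-e^{-v_R/2}\big|\le\sum_j|\ell_j(Z_j)|+\frac12\sum_j|\ell_j(Z_j^2-\mathbb EZ_j^2)|+o(1). \tag{6}$$

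*Linear terms.* We have $[B^\alpha]=R^{-1/2}(1+T+\dots+T^{R-1})[X_N^\alpha]$. So $|\ell_j(B^\alpha)|\le\epsilon_jb_\alpha$, where, since $R$ is even,
$$b_\alpha^2=\int\frac{1-\lambda^R}{R(1-\lambda)^2(1+\lambda^R)}\,dm_N^\alpha\le\int_{[1-\delta,1]}\frac{dm_N^\alpha}{1-\lambda}+\frac{\mathbb E|X_N|^2}{R\delta^2}.$$
By Cauchy–Schwarz and (ii), the first sum in (6) tends to zero as $N\to\infty$ and then $R\to\infty$.

*Quadratic terms.* Put $G=B^\alpha B^\beta-\mathbb E B^\alpha B^\beta$, $G'=G\mathbf 1_{|G|\le M}$ and $A_K=K^{-1}\sum_{l=0}^{K-1}\tau^{2lR}$. Write
$$G=A_KG+(1-A_K)(G-G')+(1-A_K)G'.$$
Since $(1-T^{2lR})^2\le l(1-T^{2R})$, we obtain
$$|\ell_j(G)|\le\mathbb E|A_KG|+2\mathbb E|G-G'|+M\sqrt K\,\epsilon_j .$$
Sum over $j$ and divide by $N$. Then let $N$, $M$, $K$ tend to infinity in that order. The last term disappears because $\sum_j\epsilon_j=O(\sqrt N)$. The middle term disappears by uniform integrability, and the first by the ergodic theorem for $(X_t)$. So the second sum in (6) tends to zero for each fixed $R$.

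Finally let $R\to\infty$. ∎

## 4. Proof of Theorem 1

Let $\mathcal T_m$ consist of finite sums of products $f_1\otimes\dots\otimes f_m$ of real functions in $C_c^\infty(\mathbb R)$. For $f\in\mathcal T_m$, put $f_N(y)=N^{-m/2}f(y/N)$ on $\mathbb Z^m$. Summation by parts gives
$$|\hat f_N(p)|\le C_jN^{m/2}(1+N|p|)^{-j}\qquad\text{for every }j. \tag{7}$$

### Step 1. Averages over fewer than $d$ directions are Gaussian

Let $1\le m\le d-1$, and let $c$ be real, finitely supported and of sum zero on $\mathbb Z^{d-m}$. Put $W_N(c,f)=\phi(c\otimes f_N)$, and write $k=(q,p)\in\mathbb T^{d-m}\times\mathbb T^m$.

By (5), $\hat c(q)\overline{\hat c'(q)}S(q,p)$ is bounded for $p$ near $0$. Its integral over $q$ is therefore continuous there. By (2) and (7),
$$\mathbb E\,W_N(c,f)W_N(c',f')\longrightarrow\langle f,f'\rangle\int\hat c(q)\overline{\hat c'(q)}\,S(q,0)\,dq. \tag{8}$$

We prove by induction on $m$ that these variables converge jointly to a centred Gaussian family with covariance (8).

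Take the first of the $m$ averaged coordinates as time. Any linear combination of the variables is of the form $Y_N$ in Proposition 7, with
$$X_N^\alpha=\phi(c_\alpha\otimes\delta_0\otimes g_{\alpha,N}),\qquad g_\alpha\in\mathcal T_{m-1}.$$
For $m=1$ the factors $g_\alpha$ are absent. In that case $(\tau^tX_N)$ does not depend on $N$ and is mixing by hypothesis. For $m>1$, by induction and (8), it converges with second moments to a Gaussian process with a spectral density. Such a process is mixing.

In both cases, the limiting spectral measure has on $|a|\le1/2$ the continuous density
$$h^{\alpha\beta}(a)=\langle g_\alpha,g_\beta\rangle\int\hat c_\alpha\overline{\hat c_\beta}\,S(q,a,0)\,dq .$$
Fejér's theorem gives (i) with $\Gamma=h(0)$, in agreement with (8).

For (ii), fix a component and drop its index. By (5) and (7), the spectral density $h_N$ of $(\tau^tX_N)$ is continuous on $|a|\le1/2$ and converges there to $h$. Since $\theta X_N=X_N$, the covariance at lag $t$ is $\int\lambda^{|t|}dm_N$. Hence $m_N(\{\pm1\})=0$ and $h_N(a)=\int P_\lambda(a)\,dm_N$ on this interval.

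For $0<a\le1/2$, consider
$$P_\lambda(0)-P_\lambda(a)=\frac{1+\lambda}{1-\lambda}\cdot\frac{\lambda z(a)}{(1-\lambda)^2+\lambda z(a)} .$$
This is at least $1/(5(1-\lambda))$ when $\lambda\ge1-a$, and at least $-a^2$ for all $\lambda$. So
$$\int_{[1-a,1]}\frac{dm_N}{1-\lambda}\le5\big(h_N(0)-h_N(a)+a^2\mathbb EX_N^2\big).$$
Let $N\to\infty$ and then $a\to0$. This proves (ii), and Proposition 7 completes the induction.

### Step 2. The last direction

Now take $x_1$ as time and write $k=(a,p)$. Extend the isometry $\hat f\mapsto\phi(f)$ in (2) by continuity. Call the preimage of a variable in $L^2(\nu)$ its *multiplier*. For $g\in\mathcal T_{d-1}$, let $X_N$ have multiplier
$$(e^{ia}-1+|p|)\,\hat g_N(p).$$

This variable is well defined, real and $\mathcal F_{[0,1]}$-measurable. Indeed, put $\zeta(p)=\sum_jz(p_j)$. Trigonometric polynomials are dense among functions of $p$ in $L^2(\zeta^2\nu)$, because that measure is finite. So $|p|\hat g_N$ is an $L^2(\nu)$-limit of trigonometric polynomials in $p$ that vanish at $0$.

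By (5), $\int|p|^2S(a,p)\,da\le C|p|$ for small $p$. With (7), this shows that $|p|\hat g_N\to0$ in $L^2(\nu)$. Thus $X_N-W_N(\delta_1-\delta_0,g)\to0$ in $L^2$.

For finitely many functions $g_\alpha$, Step 1 now gives a Gaussian limit process with spectral density $\langle g_\alpha,g_\beta\rangle z(a)S(ae_1)$. So (i) holds with $\Gamma^{\alpha\beta}=\sigma^2\langle g_\alpha,g_\beta\rangle$.

We check (ii). By Proposition 5(1), for $n\ge0$,
$$\langle[X_N],T^n[X_N]\rangle=\int e^{ina}(e^{ia}-1+|p|)^2|\hat g_N|^2d\nu=\iint\lambda^n(1-\lambda-|p|)^2\rho_p(d\lambda)\,|\hat g_N(p)|^2dp .$$
These moments determine $m_N$. The integral in (ii) is therefore $\int J_\delta(p)|\hat g_N(p)|^2dp$, where
$$J_\delta(p)=\int_{[1-\delta,1)}\frac{(1-\lambda-|p|)^2}{1-\lambda}\,\rho_p(d\lambda).$$
It suffices to show that $J_\delta$ is bounded and that $\lim_{\delta\downarrow0}\limsup_{p\to0}J_\delta(p)=0$. We ignore a null set of $p$ throughout.

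For $\lambda>0$ put $\omega=(1-\lambda)/\sqrt\lambda$. Let $n_p(d\omega)$ be the image of $\lambda^{-1}(1-\lambda^2)\rho_p(d\lambda)$ restricted to $\lambda>0$, and set
$$G_p(z)=\int\frac{n_p(d\omega)}{\omega^2+z}.$$
Then $G_p(z(a))$ is the contribution of $\lambda>0$ to $S(a,p)$. For $|a|\le\pi/2$, the remaining contribution is at most $S(\pi/2,p)\le C$. By (5) and Proposition 5(3),
$$(z+|p|^2)G_p(z)\le C\quad(0\le z\le1),\qquad (z+|p|^2)G_p(z)\to\sigma^2\quad\text{as }(z,p)\to0. \tag{9}$$

For $\delta\le1/2$, the change of variables gives
$$J_\delta(p)\le\int_{\lambda\ge1-\delta}\Big(\sqrt\lambda-\frac{|p|}\omega\Big)^2dn_p\le2\int_{\omega\le2\delta}\Big[\Big(1-\frac{|p|}\omega\Big)^2+\delta^2\Big]dn_p .$$
Since $n_p((0,1])\le2G_p(1)$ and $\int|p|^2\omega^{-2}dn_p=|p|^2G_p(0)$, this is bounded. The $\delta^2$ term contributes $O(\delta^2)$.

Put $r=|p|^2$ and $b=4\delta^2$, with $r<b$. Partial fractions give
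$$\begin{aligned}\frac12\int_{\omega^2\le b}\Big(1-\frac{|p|}\omega\Big)^2dn_p&\le\int\frac{b\,(\omega^2-r)^2}{\omega^2(\omega^2+r)(\omega^2+b)}\,dn_p\\&=rG_p(0)-\frac{4rb}{b-r}G_p(r)+\frac{(b+r)^2}{b-r}G_p(b).\end{aligned}$$
As $p\to0$ and then $\delta\to0$, the right side tends to $\sigma^2-2\sigma^2+\sigma^2=0$ by (9). This proves (ii).

For $f\in\mathcal T_d$, let $Y_N(f)$ have multiplier $(e^{ia}-1+|p|)\hat f_N(a,p)$. Proposition 7 now gives
$$Y_N(f)\Longrightarrow\mathcal N(0,\sigma^2\|f\|_2^2). \tag{10}$$

### Step 3. Conclusion

Let $g\in C_c^\infty(\mathbb R^d)$ have mean zero. Write $\xi=(\xi_1,\xi')$ and define a real $h\in L^2$ by $\hat h(\xi)=\hat g(\xi)/(i\xi_1+|\xi'|)$. Then $\|h\|_2=\|g\|_{-1}$.

Evaluate the multipliers of $\Phi_N(g)$ and $Y_N(f)$ at $\xi/N$ and divide by $N^{(d-2)/2}$. They converge to $\hat g(\xi)$ and $(i\xi_1+|\xi'|)\hat f(\xi)$. On $[-\pi N,\pi N]^d$, both are bounded by $C_j|\xi|(1+|\xi|)^{-j}$ for every $j$. In particular a neighbourhood of $\boldsymbol\pi$ contributes negligibly. Proposition 5(3), (5) and dominated convergence give
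$$\mathbb E\big(\Phi_N(g)-Y_N(f)\big)^2\longrightarrow\sigma^2\|h-f\|_2^2 .$$
Since $\mathcal T_d$ is dense in $L^2$, (10) proves the Gaussian limit. Taking $f=0$ gives convergence of variances.

For $d=2$, insert $S(k)=(\sigma^2+o(1))|k|^{-2}$ into $\mathbb E(\phi_x-\phi_0)^2=\int|e^{ik\cdot x}-1|^2d\nu$ to obtain the logarithmic asymptotics. For $d\ge3$, the measure $\nu$ is finite and has no atom at $0$. The multipliers $e^{ik\cdot x}$ then define the stationary representative. ∎

## 5. Proof of Theorem 2

Write $\eta_e$ for the increment along an edge $e$, and define $g^N$ by $\Phi_N(g)=\phi(g^N)$.

Both proofs of $\sigma>0$ use the following observation. Suppose a random set of *bad* edges satisfies
$$\mathbb P(m\text{ given edges are all bad})\le(4d)^{-m}\quad\text{for all }m. \tag{11}$$
Counting paths shows that the diameters of bad clusters have exponential tails.

Fix a nonzero test function $g$ of mean zero. Let $u(x)$ be the average of $g(\cdot/N)$ over the bad cluster of $x$, so that $\nabla u=0$ on bad edges. The difference $|u(x)-g(x/N)|$ is at most $C/N$ times the cluster diameter. It vanishes unless the cluster meets the support of $g(\cdot/N)$. Hence, for large $N$,
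$$\mathbb E\sum_xg^N(x)u(x)\ge cN^{(d-2)/2},\qquad\sum_e\|\nabla u(e)\|_{L^4}^2\le CN^{d-2}. \tag{12}$$

### 5.1 Convex potentials

Normalize $V(0)=0$, so that $w=e^{-V}\le1$. In case (B), integrals over heights are sums.

For a cube $\Lambda$, let $\mathsf F_\Lambda(\mu)$ be the relative entropy of $\mu|_{\mathcal F_\Lambda}$ with respect to the finite measure $\prod_{e\subset\Lambda}w(\eta_e)\,d\phi$, with one height pinned. We use this result of Sheffield [Sh, Chapters 2–4, 8, 9]:

> In cases (A) and (B), the specific free energy $\lim_\Lambda\mathsf F_\Lambda(\mu)/|\Lambda|$ has a unique minimizer $\mu_V$ among translation-invariant gradient laws. It is a tail-trivial gradient Gibbs measure.

This combines his ergodic decomposition, strict convexity of the even surface tension, and uniqueness and extremality of the minimal phase of slope zero. Denote the minimum by $\mathsf F_*$. Uniqueness makes $\mu_V$ invariant under reflections, and tail triviality makes it mixing.

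**Mirror positivity.** Complete a root $v_1$ to an orthogonal basis $v_1,\dots,v_d$ of roots. Let $\mu_L$ be the Gibbs measure on the torus $\mathbb Z^d/\langle2Lv_1,\dots,2Lv_d\rangle$. Let $n$ be its number of sites and $Z_L$ its partition function.

The reflection $\theta_{v_1}$ fixes pointwise the two layers $x\cdot v_1=0$ and $x\cdot v_1=L|v_1|^2$. These layers separate the torus into two halves. So $\mu_L$ is reflection positive for $\theta_{v_1}$, and it suffices to prove $\mu_L\to\mu_V$.

We first show that
$$\liminf_{L\to\infty}n^{-1}\log Z_L\ge-\mathsf F_* . \tag{13}$$
Take a cube $\Lambda$ of side $\ell$. Let $Z(\xi)$ be the partition function of its interior, given heights $\xi$ on its outer layer, counting only edges with an interior endpoint.

We claim that $Z(\xi)\le Z(0)$. In case (A), $Z$ is even and log-concave by Prékopa's theorem. In case (B), use the discrete Prékopa–Leindler inequality [KL, HKS]. It states that nonnegative functions on $\mathbb Z^m$ with
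$$f_1(x)f_2(y)\le f_3\big(\lfloor\tfrac{x+y}2\rfloor\big)f_4\big(\lceil\tfrac{x+y}2\rceil\big)$$
satisfy $\sum f_1\sum f_2\le\sum f_3\sum f_4$. The increments of the two rounded midpoints have the same sum as the original increments and differ by at most one. Convexity of $V$ therefore gives $Z(\xi)Z(-\xi)\le Z(0)^2$, which proves the claim.

Integrate the outer layer along a spanning tree. This bounds the free partition function of $\Lambda$ by $Z(0)e^{O(\ell^{d-1})}$. The same partition function is at least $e^{-\mathsf F_\Lambda(\mu_V)}$, by Jensen's inequality. Hence $\log Z(0)\ge-(\mathsf F_*+o(1))|\Lambda|$.

In case (A), choose $r>0$ with $w(2r)>0$. Then $Z(\xi)\ge c^{|\Lambda|}$ for $|\xi|_\infty\le r$. By log-concavity, $Z(\xi)\ge Z(0)^{1-1/\ell}c^{|\Lambda|/\ell}$ for $|\xi|_\infty\le r/\ell$.

Pack the torus with $K=(1+o(1))n/|\Lambda|$ disjoint cubes. Confine all heights outside their interiors to $[-r/\ell,r/\ell]$, or to $\{0\}$ in case (B). Those sites contribute a factor at least $(c/\ell)^{O(n/\ell)+o(n)}$. Letting $L\to\infty$ and then $\ell\to\infty$ proves (13).

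Next extend spanning trees of the $K$ cubes to a spanning tree of the torus. This takes $K+o(n)$ further edges. Subadditivity of entropy and $V\ge0$ give
$$K\,\mathsf F_\Lambda(\mu_L)\le-\log Z_L+(K+o(n))\,\Big|\log\int w\Big| .$$
So $\limsup_L\mathsf F_\Lambda(\mu_L)\le\mathsf F_*|\Lambda|+C$. Relative entropy has weakly compact sublevel sets. Thus $(\mu_L)$ is tight, and every limit point has specific free energy at most $\mathsf F_*$. By uniqueness, $\mu_L\to\mu_V$.

**Moments.** Use the torus with $v_i=e_i$. Let $F\ge0$ be even with $F^{2^{d-1}}w\le1$, and put $I=\int F^{2^{d-1}}w$. For a set $E$ of parallel edges,
$$\mathbb E\prod_{e\in E}F(\eta_e)\le\Big(\mathbb E\prod_{e\in\mathcal E}F(\eta_e)^{2^{d-1}}\Big)^{|E|/n}\le\big(C\max(I,I^{2^{-d}})\big)^{|E|}. \tag{14}$$
Here $\mathcal E$ consists of the $2^{1-d}n$ edges in that direction whose other coordinates are even.

The first inequality is the chessboard estimate for unit cubes [FILS]. For the second, note that $\mathcal E$ is a union of disjoint cycles. Keep only the weights on a spanning tree containing all but one edge of each cycle, and use $Z_L\ge c^n$.

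Take $F=e^{V/2^d}$ on $\{V<\infty\}$. Since $V$ grows at least linearly, increments have exponential moments uniformly in $L$. So their second moments converge to finite limits.

**Nondegeneracy in case (A).** Choose an even smooth $\chi$, compactly supported in the interior of $\{w>0\}$, with $w_0=\chi^4\le w$ and $\int(w-w_0)$ small. Given $\phi$, declare edges bad independently with probabilities $(1-w_0/w)(\eta_e)$. Any $m$ edges contain at least $m/d$ parallel ones, so (14) gives (11).

Put $U=-\log w_0$ and $\Xi=\sum_{e\text{ good}}U'(\eta_e)\nabla u(e)$. Condition on the bad set. Translation of $\phi$ in the direction $u$ then changes only the smooth factors $w_0$ in the density. Integration by parts gives
$$\mathbb E[\phi(g^N)\,\Xi]=\mathbb E\sum_xg^N(x)u(x),\qquad\mathbb E\,\Xi^2=\mathbb E\sum_{e\text{ good}}U''(\eta_e)\,(\nabla u(e))^2 .$$
The function $(U'')^2w_0/w=16(\chi'^2-\chi\chi'')^2/w$ is bounded. So $U''(\eta_e)\mathbf 1_{e\text{ good}}$ is bounded in $L^2$, and (12) gives $\mathbb E\,\Xi^2\le CN^{d-2}$. By Cauchy–Schwarz, $\mathbb E\phi(g^N)^2\ge c>0$. Let $L\to\infty$ and then $N\to\infty$ to obtain $\sigma>0$.

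### 5.2 Gaussian scale mixtures

A *cell* $C$ is a single edge or, in the isotropic model, the set of $2d$ edges at a site. Introduce a mixing variable $\kappa_C$ for each cell, and put $c_e=\sum_{C\ni e}\kappa_C$.

Impose zero values outside a finite set $\Lambda$. Given $\kappa$, the field is then centred Gaussian, with
$$\operatorname{Var}(\phi(f)\mid\kappa)=\sup_{h=0\text{ off }\Lambda}\Big(2\sum_x f(x)h(x)-\sum_ec_e(\nabla h(e))^2\Big). \tag{15}$$
So $R_e^\Lambda=\operatorname{Var}(\eta_e\mid\kappa)$ is at most $1/c_e$, decreases in $\kappa$, and increases in $\Lambda$.

**The limit exists.** The law $\mathsf P_\Lambda$ of $\kappa$ has a density with respect to $\gamma^\otimes$. It is proportional to $(\det L_\Lambda)^{-1/2}$, where $L_\Lambda$ is the weighted Dirichlet Laplacian. Its logarithmic derivative in $\kappa_C$ is $-\frac12\sum_{e\in C}R_e^\Lambda$.

This derivative is increasing in $\kappa$, so $\mathsf P_\Lambda$ satisfies the FKG inequality. Comparing logarithmic derivatives gives the stochastic ordering
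$$\gamma_-^\otimes\preceq\mathsf P_{\Lambda'}\preceq\mathsf P_\Lambda\preceq\gamma^\otimes\quad(\Lambda\subset\Lambda'),\qquad\gamma_-(d\kappa)\propto\kappa^{-|C|/2}\gamma(d\kappa). \tag{16}$$
The integrability assumptions make $\gamma_-$ normalizable.

Hence $\mathsf P_\Lambda$ decreases to a law $\mathsf P$ that does not depend on the exhaustion. Under a monotone coupling, (15) increases to the supremum over all finitely supported $h$, which is finite for $f$ of sum zero. The gradient fields therefore converge, and the limit has all lattice symmetries.

In a centred cube, condition on the heights and mixing variables located on a mirror. The two sides are then independent mirror images. So the limit is mirror-positive.

**Second moments.** In the isotropic model, $\mathbb E\eta_e^2\le\int\kappa^{-1}d\gamma_-<\infty$.

In the edge model, let $G$ consist of two unit squares sharing $e$, and consider the same model on $G$ with free boundary. Its conditional variances satisfy $R^\Lambda_{e'}\le R^G_{e'}$ for $e'\in G$. Compare logarithmic derivatives again, using $\gamma_-$ on the edges outside $G$. This shows that $\mathsf P_\Lambda$ dominates the mixing law of $G$ on the edges of $G$. Therefore
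$$\mathbb E\eta_e^2\le\mathbb E_G\,\eta_e^2=\frac{\int t^2w(t)\,(w*w*w)(t)^2\,dt}{\int w(t)\,(w*w*w)(t)^2\,dt}.$$
The function $w*w*w$ is integrable and decreasing in $|t|$, so it is at most $C/|t|$. The right side is therefore finite.

**Mixing.** Let $F,G\ge0$ be bounded, continuous, increasing local functions of $\kappa$. By FKG and (16), for large $|x|$,
$$\mathsf P(F)\mathsf P(G)\le\mathsf P(F\,\tau_xG)\le\mathsf P_{\Lambda\cup(\Lambda+x)}(F\,\tau_xG)=\mathsf P_\Lambda(F)\mathsf P_\Lambda(G).$$
Such functions are total in $L^2$. Letting $\Lambda\uparrow\mathbb Z^d$ shows that $\mathsf P$ is mixing.

Let $K(e,e')=\operatorname{Cov}(\eta_e,\eta_{e'}\mid\kappa)$. In finite volume, $\sum_{e'}c_{e'}K(e,e')^2=R_e^\Lambda\le1/c_e$. The bound persists in the limit by Fatou's lemma. The variables $1/c_{e'}$ are tight, so $K(e,e')\to0$ in probability as $e'\to\infty$.

Conditional Gaussianity and mixing of $\mathsf P$ now show that $e^{i\phi(f)}$ and $\tau_xe^{i\phi(f')}$ are asymptotically uncorrelated. These exponentials are total in $L^2$, so $\phi$ is mixing.

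**Nondegeneracy.** Call an edge bad if it belongs to a cell with $\kappa_C>M$. By (16), $m$ given edges are all bad with probability at most $2^m\gamma((M,\infty))^{m/(2d)}$. So (11) holds for large $M$.

Good edges have $c_e\le2M$. Take $h=sN^{-(d-2)/2}u$ in the infinite-volume form of (15). Then (12) gives $\mathbb E\Phi_N(g)^2\ge2cs-2CMs^2$, which is positive for small $s$. Thus $\sigma>0$. ∎

## 6. Consequences for priors

**Proof of Corollary 3.** We have $\langle u_N,g\rangle=r_N\Phi_N(g-g_0\int g)$. So the three alternatives follow from Theorems 1 and 2.

The likelihood is a bounded, positive, continuous function of finitely many such variables. Hence convergence of priors gives convergence of posteriors. Bounded second moments give convergence of posterior means.

The limiting Gaussian prior has squared Cameron–Martin norm $(r\sigma)^{-2}\int|\nabla u|^2$ on $\{\int ug_0=0\}$. This identifies its posterior mean as the stated minimizer. ∎

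**Proof of Theorem 4.** Write $u_N=\phi^{(N)}_{\lfloor N\cdot\rfloor}$, let $u$ be the limit, and fix $s\in\mathbb R$. The function
$$C_N(x)=\mathbb E\exp\big(is(\phi^{(N)}_x-\phi^{(N)}_0)\big)$$
is positive definite, with a spectral probability measure $\nu_N$.

Apply mirror positivity to $\sum_jc_j\exp(is(\phi^{(N)}_{x_j}-\phi^{(N)}_0))$. This shows that $C_N(x-\theta_vy)$ is positive semidefinite on each half-space. So the restriction of $\nu_N$ to $\mathbb T^d\setminus\{0\}$ is admissible.

By Proposition 5(2) and the fact that $\nu_N$ has mass one,
$$\nu_N\{r\le|k|_\infty\le2r\}\le C\,r^{d-2}z(2r)S(2re_1)\le\frac{C'\,r^{d-2}}{\int_{2r}^1t^{d-3}\,dt}.$$
The constants depend only on $d$. Since $d\ge2$, the bound tends to zero as $r\to0$, uniformly in $N$.

Let $\psi$ be a Schwartz function with $\hat\psi$ compactly supported away from $0$. Let $b_x$ be its integral over the cell $(x+[0,1)^d)/N$. Then $|\hat b|\le\|\psi\|_1$. By Poisson summation, $\hat b$ is supported in $N^{-1}\operatorname{supp}\hat\psi$. Consequently
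$$\mathbb E\Big|\int\psi\,e^{isu_N}\Big|^2=\int|\hat b|^2d\nu_N\longrightarrow0,$$
and $\int\psi\,e^{isu}=0$ almost surely.

Using a countable dense family of such $\psi$, we see that the Fourier transform of $e^{isu}$ is almost surely supported at $0$. So $e^{isu}$ is a bounded polynomial, and hence constant. Taking $s=1$ and $s=\sqrt2$ shows that $u$ is constant. ∎
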